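\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Vir}{Vir}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\sloppy

\title[Quantization of elliptic Virasoro orbits]{Quantization of elliptic Virasoro coadjoint orbits and $L^2$-cohomology}
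\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Teichm\"uller space of a disk with a cone point of angle $2\pi\beta$, $\beta\notin\Z$, is an elliptic Virasoro coadjoint orbit. For $\beta>1$ its energy is unbounded below, and the associated highest weight module is not unitary. We quantize these orbits by $L^2$ Dolbeault cohomology with respect to the SLE welding measure. For every non-integer $\beta>0$ and all large central charges, the cohomology vanishes in every degree except $\lfloor\beta\rfloor$, where it is a nonzero unitary representation of the Virasoro group. This is a Virasoro analogue of the cohomological realization of the discrete series.

For $\beta>1$ the representation has no subrepresentation of positive energy. It contains states of almost minimal uncertainty centred on the orbit, and so do some of its irreducible constituents. Our estimates are uniform up to distance $O(1/c)$ from the integers, so the exceptional orbits also arise as classical limits of irreducible unitary representations.
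\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Virasoro coadjoint orbits are the phase spaces of boundary degrees of freedom in low-dimensional gravity \cite{AS,witten}, and several of them are Teichm\"uller spaces. Alekseev and Meinrenken \cite{AM} identified the first exceptional orbit with the Teichm\"uller space of the disk. Alekseev, Dalipi and Shatashvili \cite{ADS} added a cone point of angle $2\pi\beta$. For $\beta\notin\Z$ they obtained the elliptic orbit
\[
\cO_\beta\cong S^1\backslash\Diff(S^1)
\]
through the Hill potential $\beta^2/4$. For integer $\beta$ their $2$-form degenerates and descends to an exceptional orbit.

The orbit method predicts that these spaces have unitary quantizations. For $\beta\le1$ they are the highest weight representations. For $\beta>1$ the energy is unbounded below, the invariant K\"ahler form is indefinite, and the highest weight module is not unitary. The problem of quantizing orbits of this kind goes back to Witten \cite{witten}.

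In this paper, we construct a unitary quantization of every elliptic orbit at large central charge. Our model is Schmid's theorem \cite{schmid} on semisimple groups, conjectured by Kostant and Langlands. There, a regular elliptic orbit with $n$ negative directions is quantized by its $L^2$ Dolbeault cohomology in degree $n$. We prove that the cohomology of $\cO_\beta$ behaves in the same way, with $n=\lfloor\beta\rfloor$.

Earlier geometric constructions concern holomorphic sections, that is, degree zero. Kirillov and Yuriev \cite{KY,kirillov} realized highest weight modules on spaces of univalent functions. Neeb and Salmasian \cite{NS} classified positive energy representations by holomorphic induction, and \cite{EFP} is a recent treatment of their characters. Raeymaekers \cite{raeymaekers} quantized the higher exceptional orbits perturbatively and obtained non-unitary modules. Unitary representations without positive energy are known from other constructions, such as tensor products (see \cite{neretin}), but we know of none that was obtained by quantizing $\cO_\beta$ with $\beta>1$.

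The search for a suitable measure was begun by Pickrell \cite{pickrell} and by Airault and Malliavin \cite{AiM}. We use the welding of Zhan's SLE loop \cite{zhan}. Its quasi-invariance is due to Baverez and Jego \cite{BJ} and to Fan and Sung \cite{FS}. The fact that it leads to a unitary action of the Virasoro algebra with $c\ge25$ is pointed out in \cite{baverez}, following \cite{BJ}. Our contribution concerns the higher cohomology.

To state the results, fix $c>25$ and $\beta>0$, and put
\begin{equation}\label{eq:parameters}
\tau=\frac c{12},\qquad h=\frac c{24}(1-\beta^2),\qquad
\lambda_k=2kh+\tau(k^3-k)=\tau k(k^2-\beta^2).
\end{equation}
At level $c$, the Kirillov--Kostant--Souriau form has the coefficient $\lambda_k$ on the $k$th Fourier mode. It is negative exactly for $1\le k<\beta$. We denote by $H^q_{(2)}(\cO_\beta,c)$ the $L^2$ Dolbeault cohomology of the prequantum line bundle (Definition \ref{def:cohomology}). As is usual in infinite dimensions, the measure lives on a completion of the orbit. We call $(c,\beta)$ \emph{regular} if
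\begin{equation}\label{eq:regular}
c\,\min_{k\ge1}\Big|1-\frac{\beta^2}{k^2}\Big|>26(n+1),\qquad n=\lfloor\beta\rfloor .
\end{equation}
For $\beta\notin\Z$ this holds for all large $c$. The first theorem determines the degree in which the cohomology lives.

\begin{maintheorem}\label{thm:A}
For each integer $n\ge0$ there is a constant $c_n$ such that the following holds for all regular pairs $(c,\beta)$ with $\lfloor\beta\rfloor=n$.
\begin{enumerate}
\item[(i)] $H^q_{(2)}(\cO_\beta,c)=0$ for $q\ne n$. The space $H^n_{(2)}(\cO_\beta,c)$ is a Hilbert space of harmonic forms, and it carries a strongly continuous unitary representation of the Virasoro group with central charge $c$.
\item[(ii)] If $c\ge c_n$, then $H^n_{(2)}(\cO_\beta,c)\ne0$.
\item[(iii)] For $n=0$ this is the irreducible representation of highest weight $(c,h)$. For $n\ge1$ the energy $L_0$ is unbounded below on every nonzero closed invariant subspace.
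\end{enumerate}
\end{maintheorem}

Thus the degree increases by one across each of the values of $\beta$ at which the form of \cite{ADS} degenerates. The second theorem recovers the orbit from the representation. It provides a substitute for the highest weight vector, in which the first $n$ creation and annihilation operators exchange roles.

\begin{maintheorem}\label{thm:B}
Let $(c,\beta)$ be regular, $n=\lfloor\beta\rfloor$ and $c\ge c_n$.
\begin{enumerate}
\item[(i)] There is a unit vector $v\in H^n_{(2)}(\cO_\beta,c)$ such that
\begin{equation}\label{eq:coherent}
L_0v=\Big(h-\frac{n(n+1)}2\Big)v,\qquad
\sum_{k=1}^n\frac{\|L_{-k}v\|^2}{k^3}+\sum_{k>n}\frac{\|L_kv\|^2}{k^3}\le C_n ,
\end{equation}
where $C_n$ depends only on $n$.
\item[(ii)] There is an irreducible, strongly continuous unitary representation of the Virasoro group with central charge $c$ which contains a unit vector satisfying \eqref{eq:coherent}. It occurs in a direct integral decomposition of $H^n_{(2)}(\cO_\beta,c)$.
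\end{enumerate}
\end{maintheorem}

In the state $v$, the mean of $L_k$ is $(h+O(1))\delta_{k,0}$, and
\[
\|L_kv\|^2+\|L_{-k}v\|^2=|\lambda_k|+O(k^3)\qquad(k\ge1)
\]
uniformly in $c$. To leading order, the mean is the base point of $\cO_\beta$ and the variance is the least that the commutation relations allow. Condition \eqref{eq:regular} permits $\beta$ to converge to a positive integer $m$ as $c\to\infty$. The variance of the modes $\pm m$, divided by $c$, then tends to zero, and one obtains the mean and variance of the exceptional orbit $\mathrm{PSU}^{(m)}(1,1)\backslash\Diff(S^1)$.

We do not prove that the whole space $H^n_{(2)}$ is irreducible for $n\ge1$, and we do not compute $c_n$. Integer values of $\beta$ are reached only in the limiting sense just described.

The paper is organized in three further Sections and an Appendix. Section 2 constructs the prequantum Hilbert space. Section 3 develops Hodge theory for the Dolbeault complex, where the main difficulty is to prove the Bochner formula on the maximal domain. Section 4 proves the two theorems. Appendix A contains two estimates for univalent functions.

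\section{Virasoro coadjoint orbits and conformal welding}

In this Section, we complete $\Diff(S^1)$ to a space of Jordan curves and construct two commuting unitary representations on it.

\subsection{The space of weldings}

\subsubsection{The Virasoro group}
We use the relations
\[
[L_j,L_k]=(j-k)L_{j+k}+\tau(j^3-j)\delta_{j+k,0}.
\]
For a vector field $X=\sum X_kz^{k+1}\partial_z$ on the circle, put $L(X)=\sum X_kL_k$. The field is real if $X_{-k}=-\overline{X_k}$. The Virasoro group $\Vir$ is the simply connected central extension of $\widetilde{\Diff}(S^1)$ by $\mathbb R$. Inner products are linear in the first argument.

\subsubsection{Pairs of univalent functions}
Consider pairs $(f,g)$ of univalent functions on $\DD$, vanishing at $0$, such that the images of $f$ and $1/g$ are the two sides of a Jordan curve. Let $\Xi$ be the set of such pairs modulo $(f,g)\sim(\lambda f,g/\lambda)$, $\lambda\in\C^*$. It has an involution which exchanges $f$ and $g$. Put
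\begin{gather*}
\hat f=\frac f{f'(0)}=z+\sum_{k\ge1}a_kz^{k+1},\qquad
\hat g=\frac g{g'(0)}=z+\sum_{k\ge1}b_kz^{k+1},\\
R=f'(0)g'(0),\qquad \vartheta=-\log|R|\ge0 .
\end{gather*}
A point of $\Xi$ is determined by $\hat f$ and $R/|R|$. Let $\widetilde\Xi$ be the $\Z$-cover on which $\log R$ is defined.

The equation $f(e^{ix})g(e^{-i\chi(x)})=1$ defines the welding homeomorphism $\chi$. On $\widetilde\Xi$ it has the lift
\[
\chi(x)=x+\arg R+\arg(\hat f/z)(e^{ix})+\arg(\hat g/z)(e^{-i\chi(x)}).
\]
By conformal welding, the smooth curves in $\Xi$ are identified with $\Diff(S^1)$.

\subsubsection{The two actions}
The group $\Diff(S^1)$ acts on $\Xi$ on the right as follows. Extend $\varphi$ to a quasiconformal map $\tilde\varphi$ of $\DD$ fixing $0$. Replace $f$ by $\Psi\circ f\circ\tilde\varphi$ and $1/g$ by $\Psi\circ(1/g)$, where $\Psi$ is the quasiconformal map of the sphere, fixing $0$ and $\infty$ and with dilatation zero off $f(\DD)$, which makes the new $f$ holomorphic. This replaces $\chi$ by $\chi\circ\varphi$, and it lifts to an action of $\widetilde{\Diff}(S^1)$ on $\widetilde\Xi$.

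With $\mathcal S$ the Schwarzian derivative, define polynomials in the $a_j$ by
\[
p(z)=\Big(\frac{zf'}f\Big)^2=\sum_kp_kz^k,\qquad z^2\mathcal S(f)=\sum_ks_kz^k,\qquad
p\,\hat f^{-i}=\sum_kA_{k,i}z^k .
\]
The field $X$ acts on functions by $\sum X_k\ell_k$. The derivations $\ell_k$ satisfy $\ell_k\overline F=-\overline{\ell_{-k}F}$ and are given by the variational formulas of \cite{KY,kirillov}, which need no regularity of the curve. For $k\ge1$,
\begin{equation}\label{eq:variation}
\begin{gathered}
\ell_k\hat f=z^{k+1}\hat f',\qquad \ell_k\hat g=0,\qquad \ell_kR=0,\\
\ell_0\hat f=z\hat f'-\hat f,\qquad \ell_0\hat g=0,\qquad \ell_0R=R,\\
\ell_{-k}\hat f=z^{1-k}\hat f'-\sum_{i=0}^kA_{k,-i}\hat f^{1-i}=\sum_{i\ge1}A_{k,i}\hat f^{1+i},\\
\ell_{-k}\hat g=\sum_{i=1}^kA_{k,-i}R^i\hat g^{1+i},\qquad \ell_{-k}R=p_kR .
\end{gathered}
\end{equation}
By the same references, the operators
\[
L_k=\ell_k+\tau s_{-k}\qquad(k\in\Z)
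\]
satisfy the Virasoro relations. Here $s_j=0$ for $j\le1$.

Conjugating by the involution gives a second action, by postcomposition on $\chi$. Objects which belong to it are marked by a prime. The operators $L_k$ and $L'_l$ commute. Indeed, the two actions on $\widetilde\Xi$ commute, and for $k,l\ge1$ the chain rule for $\mathcal S$ gives
\[
\ell_{-k}s'_l=\sum_{i\ge1}(i^3-i)A_{k,-i}A'_{l,-i}R^i=\ell'_{-l}s_k .
\]

The orbit $\cO_\beta$ is the set of smooth curves modulo the rotations of the second action. Sections of its prequantum line bundle are the functions on $\widetilde\Xi$ with $L'_0F=hF$, and the Cauchy--Riemann equations read $L'_kF=0$ for $k\ge1$.

\subsection{The prequantum Hilbert space}

\subsubsection{The welding measure}
Define $\kappa\in(0,4)$ by $c=13+6(\kappa/4+4/\kappa)$. The SLE$_\kappa$ loop measure on curves separating $0$ from $\infty$ induces a probability measure on curves modulo scaling. Choosing the rotations of $f$ and $g$ uniformly, we obtain a probability measure $\nu$ on $\Xi$. It is invariant under the involution, by the M\"obius invariance of the loop measure \cite{zhan}. Put $\hat\nu=|R|^{-2}\nu$. We need two further facts about $\nu$, which we state in our notation.

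\begin{theorem}[Baverez--Jego {\cite[Theorem 1.2, Corollary 1.3]{BJ}}]\label{thm:BJ}
Let $\varphi_t$ be the flow of a real field $X$ with finitely many modes. For every Borel set $S\subset\Xi$,
\[
\hat\nu(S\varphi_t)=\int_S\exp\Big(2\tau\operatorname{Re}\int_0^t\sum_kX_{-k}\,s_k(\xi\varphi_r)\,dr\Big)\,d\hat\nu(\xi).
\]
\end{theorem}

\begin{theorem}[Ang--Cai--Sun--Wu {\cite[Theorem 1.3]{ACSW}}]\label{thm:ACSW}
For $\lambda<1-\kappa/8$,
\[
\int e^{\lambda\vartheta}d\nu=\frac{\sin(\pi(1-\kappa/4))}{\pi(1-\kappa/4)}\cdot\frac{\pi x}{\sin\pi x},
\qquad x^2=\Big(1-\frac\kappa4\Big)^2+\frac{\lambda\kappa}2 .
\]
\end{theorem}

Let $G$ be $|R|^y$, with $y\ge2$, times a polynomial in $a_j$, $b_j$, $R/|R|$ and their conjugates. Differentiating in Theorem \ref{thm:BJ} gives
\begin{equation}\label{eq:ibp}
\int(\ell_{-k}G+\tau s_kG)\,d\hat\nu=0\qquad(k\ge0).
\end{equation}

\subsubsection{Unitary representations}
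Let $\cH$ be the Hilbert space of functions $F$ on $\widetilde\Xi$ such that $Fe^{-ih\arg R}$ descends to an element of $L^2(\Xi,\hat\nu)$. It is the orthogonal sum of the joint eigenspaces of $L_0$ and $L_0'$. The eigenvalues, called weights, lie in $h+\Z$. Let $\cA\subset\cH$ be the sum of the spaces
\[
\cA_{r,r'}=\C[a_j,\bar a_j:j\ge1]\,R^r\bar R^{r'},\qquad r,r'\in\mathbb R,\quad r-r'\in h+\Z,\quad r+r'\ge1 .
\]
Each $a_j$ is bounded. By the Stone--Weierstrass theorem, $\cA_{r,r'}$ is dense in the eigenspace $L'_0=r-r'$. By \eqref{eq:variation} and \eqref{eq:ibp}, the $L_k$ preserve $\cA_{r,r'}$, and $\la L_{-k}F,G\ra=\la F,L_kG\ra$ on $\cA$.

\begin{proposition}\label{prop:group}
There are commuting, strongly continuous unitary representations $U$ and $U'$ of $\Vir$ on $\cH$, exchanged by the involution. For $F\in\cA$ and every smooth real field $X$, the derivative of $U(\exp tX)F$ at $t=0$ is $L(X)F$, and $\|L_kF\|$ grows at most polynomially in $k$.
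\end{proposition}

\begin{proof}
By the distortion theorems, $p_k$, $s_k$ and $A_{k,i}$ (for fixed $i$) grow at most polynomially in $k$, uniformly on $\Xi$. The Virasoro relations say that $X\mapsto\tau\sum X_{-k}s_k$, together with the central character, is a Lie algebra cocycle. Since $\Vir$ is simply connected, integrating it along paths and exponentiating gives a multiplier $j(\xi,\varphi)$. Put
\[
(U(\varphi)F)(\xi)=j(\xi,\varphi)F(\xi\varphi).
\]
By Theorem \ref{thm:BJ}, this is unitary on the subgroup generated by the centre and the flows of fields with finitely many modes. That subgroup is dense.

For $F\in\cA$, the function $U(\varphi)F$ and its derivatives along paths are bounded by $C|R|$, locally uniformly. By dominated convergence, $\varphi\mapsto U(\varphi)F$ is continuous and has the stated derivative. Hence $U$ extends to $\Vir$. The representations commute because the pointwise operators $L(X)$ and $L'(Y)$ do.
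\end{proof}

\begin{lemma}\label{lem:weakstrong}
Let $T$ be a finite matrix whose entries are finite linear combinations of $1$ and the $L_k$, acting on tuples of elements of $\cA$. Then the closure of $T$ is the adjoint of its formal adjoint $T^\dagger$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:analytic}, tuples of elements of $\cA$ are analytic vectors for the symmetric operator $\left(\begin{smallmatrix}0&T^\dagger\\T&0\end{smallmatrix}\right)$. It is essentially self-adjoint by Nelson's theorem \cite{nelson}, which is the assertion.
\end{proof}

From now on $L_k$ denotes the closure, so that $L_k^*=L_{-k}$. On vectors of weight $m$, the domains of $L_k$ and $L_{-k}$ agree, and
\begin{equation}\label{eq:sl2}
\|L_{-k}v\|^2=\|L_kv\|^2+\big(2km+\tau(k^3-k)\big)\|v\|^2 .
\end{equation}
A weight vector lies in this domain exactly when it is differentiable along the flows of the real fields with modes $\pm k$. Hence a bounded operator which commutes with $U$ commutes with each $L_k$. Lemma \ref{lem:weakstrong} also shows that a weight vector in the domains of finitely many $L_k$ is a limit of elements of $\cA$ in all their graph norms at once.

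\subsubsection{Highest weight vectors}
Let $\operatorname{Par}(j)$ be the number of partitions of $j$, which is zero for $j<0$.

\begin{proposition}\label{prop:hw}
The space of $v\in\cH$ with $L_0v=mv$, $L'_0v=m'v$ and $L_kv=0$ for all $k\ge1$ has dimension at most $\operatorname{Par}(m'-m)$.
\end{proposition}

\begin{proof}
Choose $r,r'\ge1$ with $r-r'=m'$. The Verma module of weight $(c,r)$ is irreducible, since $c>1$ and $r>0$. Comparing graded dimensions, we see that $\C[a]R^r$ is generated from $R^r$ by the $L_{-k}$, $k\ge1$. For $P,Q\in\C[a]$,
\[
L_{-k}(PR^r)\,\bar Q\bar R^{r'}=L_{-k}(P\bar QR^r\bar R^{r'})+P\,\overline{\ell_kQ}\,R^r\bar R^{r'} .
\]
By induction on the degree in $a$, it follows that
\[
\cA_{r,r'}=\C[\bar a]R^r\bar R^{r'}+\sum_{k\ge1}L_{-k}\cA_{r,r'} .
\]
The vector $v$ is orthogonal to the last sum. It is therefore determined by its inner products with the monomials of weight $m$ in $\C[\bar a]R^r\bar R^{r'}$. There are $\operatorname{Par}(m'-m)$ of them.
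\end{proof}

\section{The Dolbeault complex}

In this Section, we define the complex and compute its Laplacian. Everything applies to either of the two actions, and we omit primes. The weight $h$ may be any real number, and $\lambda_k=2kh+\tau(k^3-k)$.

\subsection{The Bochner formula}

\subsubsection{Forms}
Let $\Lambda$ be the exterior algebra on orthogonal generators $e^k$, $k\ge1$, with $\|e^k\|^2=k^{-3}$. This is dual to an invariant K\"ahler metric of Sobolev class $H^{3/2}$ on the orbit. Write $\ve_k$ for exterior multiplication by $e^k$ and $\iota_k$ for contraction, so that $\ve_k^*=k^{-3}\iota_k$. For a finite set $I\subset\Z_{>0}$, let $e^I$ be the corresponding monomial, and call $|I|=\sum_{k\in I}k$ its level.

Let $C^q$ be the Hilbert space of forms $u=\sum_{\#I=q}u_Ie^I$ in which $u_I\in\cH$ has weight $h-|I|$. The Dolbeault operator is
\[
d=\sum_{k\ge1}\ve_kL_k-\sum_{1\le j<k}(j-k)\ve_j\ve_k\iota_{j+k}.
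\]
Each component of $du$ is a finite sum, which makes sense as a functional on $\cA$. We give $d$ its maximal domain: $u\in\Dom d$ if these functionals are the components of an element of $C^{q+1}$. Then $d$ is closed and $d^2=0$. By Lemma \ref{lem:weakstrong}, one may equally test against all weight vectors in $\bigcap_k\Dom L_k$. Hence $d$ commutes with every bounded operator which commutes with the group action used to define it.

\begin{definition}\label{def:cohomology}
$H^q_{(2)}(\cO_\beta,c)$ is the space $\ker d/\operatorname{im}d$ in degree $q$, formed with the operators $L'_k$ and the weight $h$ of \eqref{eq:parameters}. The group $\Vir$ acts on it by $U$.
\end{definition}

Let $\cD$ be the span of the weight vectors $v\in\bigcap_k\Dom L_k$ for which
\[
E(v)=\sum_{k\ge1}k^{-3}\|L_kv\|^2<\infty .
\]
By Lemma \ref{lem:area} and Theorem \ref{thm:ACSW}, $\cA\subset\cD$. On each weight space, $E$ is a closed form. Let $N$ be its self-adjoint operator, and let $\cD_2\subset\cD$ be the span of the domains of $N$ in the weight spaces. Denote by $\cC$ and $\cC_2$ the forms with finitely many components, all lying in $\cD$ and in $\cD_2$, respectively. Clearly $\cC\subset\Dom d$.

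\subsubsection{The connection}
Define derivations of $\Lambda$ by
\[
\Gamma_{-k}=\sum_{j\ge1}(j+2k)\ve_{j+k}\iota_j,\qquad
\Gamma_k=\Gamma_{-k}^*=\sum_{j\ge1}\frac{(j+2k)j^3}{(j+k)^3}\ve_j\iota_{j+k}\qquad(k\ge0),
\]
and put $\nabla_k=L_k+\Gamma_k$ for $k\in\Z$. Note that $\nabla_0=h$ on $C^q$. In the orthonormal basis of $\Lambda^1$, the entries of $\Gamma_{\pm k}$ are $(j+2k)(j/(j+k))^{3/2}\le2j$. Hence
\begin{equation}\label{eq:Gamma}
\|\Gamma_{\pm k}\|\le2qm\quad\text{on forms of degree $q$ and level $m$.}
\end{equation}
The identity $(j+2k)j^3-(k+2j)k^3=(j-k)(j+k)^3$ shows that $d=\sum_{k\ge1}\ve_k\nabla_k$. Therefore $\cC\subset\Dom d^*$, and on $\cC$ we have $d^*=\sum_{k\ge1}k^{-3}\nabla_{-k}\iota_k$. Put
\[
B(u,\psi)=\sum_{k\ge1}k^{-3}\la\nabla_ku,\nabla_k\psi\ra,\qquad
M=\sum_{k\ge1}\frac{\lambda_k-\rho_k}{k^3}\ve_k\iota_k,\qquad \rho_k=\frac{13k^3-k}6 .
\]
The operator $M$ is bounded in each degree. The numbers $-\rho_k$ are the Ricci curvatures found by Bowick and Rajeev \cite{BR}.

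\begin{proposition}\label{prop:bochner}
For $u\in\cC$,
\[
\|du\|^2+\|d^*u\|^2=B(u,u)+\la Mu,u\ra .
\]
\end{proposition}

\begin{proof}
First let the coefficients lie in $\cA$. Component by component, we have
\begin{align*}
d\iota_k+\iota_kd&=\nabla_k-\sum_{j\ge1}\frac{(k+2j)k^3}{(j+k)^3}\ve_j\iota_{j+k},\\
[d,\nabla_{-k}]&=\sum_{j=1}^k(k+j)\ve_j\nabla_{j-k}+\tau(k^3-k)\ve_k .
\end{align*}
The first identity follows from $d=\sum\ve_j\nabla_j$. By the Leibniz rule, it suffices to check the second on functions and on the generators $e^m$. On functions it is the Virasoro relation. On $e^m$ it follows from
\[
(m+2k)(b-a)=(b+k)(b-k-a)-(a+k)(a-k-b)\qquad(a+b=m+k).
\]

Now use
\[
d\,\nabla_{-k}\iota_k+\nabla_{-k}\iota_k\,d=\nabla_{-k}(d\iota_k+\iota_kd)+[d,\nabla_{-k}]\iota_k,
\]
multiply by $k^{-3}$ and sum over $k$. Besides $\sum k^{-3}\nabla_{-k}\nabla_k$, we get terms ending in $\iota_m$. For each $m$, their sum is $m^{-3}$ times
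\[
\big(2m(h-m)+\tau(m^3-m)\big)\ve_m\iota_m-\sum_{\substack{j+k=m\\ j,k\ge1}}(k+2j)[\nabla_{-k},\ve_j]\iota_m .
\]
We have $[\nabla_{-k},\ve_j]=(j+2k)\ve_m$ and
\[
2m^2+\sum_{j=1}^{m-1}(m+j)(2m-j)=\rho_m ,
\]
so these terms add up to $M$.

Suppose that all indices in $u$ are at most $K$, so that $\iota_mu=0$ for $m>K$. Summing only over $k\le K$ and pairing with $u$, we obtain
\[
\Big\|\sum_{k\le K}\ve_k\nabla_ku\Big\|^2+\|d^*u\|^2=\sum_{k\le K}k^{-3}\|\nabla_ku\|^2+\la Mu,u\ra .
\]
This involves finitely many $L_k$, so it extends to coefficients in $\cD$ by Lemma \ref{lem:weakstrong}. For $k>K$ we have $\nabla_ku=L_ku$, and the forms $\ve_kL_ku$ are orthogonal to each other and to the remaining part of $du$. Adding $\sum_{k>K}k^{-3}\|L_ku\|^2$ to both sides completes the proof.
\end{proof}

\subsection{Hodge theory}
In each degree, let $W\subset C^q$ be the completion of $\cC$ in the norm $\|u\|_W^2=B(u,u)+\|u\|^2$. By Proposition \ref{prop:bochner}, $W\subset\Dom d\cap\Dom d^*$. We need equality. On a complete manifold of finite dimension this is standard, and for the flat Wiener space see \cite{shigekawa}. In our case the $\Gamma_k$ are unbounded. We combine Nirenberg's difference quotients with a cutoff in the level, in the manner of Gaffney's cutoff in the distance.

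\subsubsection{Regularity}

\begin{lemma}\label{lem:regularity}
$L_j\cD_2\subset\cD$ for all $j\in\Z$.
\end{lemma}

\begin{proof}
Put $w_0=1$, and $w_k=k^{-3}-\frac12k^{-6}$, $w_{-k}=\frac12k^{-6}$ for $k\ge1$. The closed form
\[
\tilde E(v)=\|v\|^2+\sum_{k\in\Z}w_k\|L_kv\|^2
\]
on $\cH$ is the orthogonal sum of its restrictions to the weight spaces. By \eqref{eq:sl2}, each restriction differs from $E$ by a multiple of $\|v\|^2$.

Let $\mathfrak v$ be the Hilbert space with orthonormal basis $1$ and $\sqrt{w_k}L_k$, $k\in\Z$. Then $\tilde E(v)$ is the squared Hilbert--Schmidt norm of the map $T_v:\mathfrak v\to\cH$, $Y\mapsto Yv$. Let $X$ be a real field with modes $\pm j$, and let $U_t=U(\exp tX)$. In our basis, $\operatorname{ad}X$ is a band matrix. Its Hermitian part is bounded, because $w_{k+j}/w_k=1+O(1/|k|)$. Thus $\Ad(\exp tX)$ has norm at most $e^{C|t|}$ on $\mathfrak v$.

Pairing with $\cA$ and using Proposition \ref{prop:group}, we find $T_{U_tv}=U_tT_v\Ad(\exp(-tX))$. So $U_t$ preserves the domain of $\tilde E$, and
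\[
e^{-2C|t|}\tilde E(v)\le\tilde E(U_tv)\le e^{2C|t|}\tilde E(v).
\]
If $v\in\cD_2$, then $\tilde E(v,\cdot)=\la y,\cdot\ra$ for some $y\in\cH$. For $\psi$ in the domain of $\tilde E$,
\[
\tilde E(U_tv-v,\psi)=\big(\tilde E(U_tv,\psi)-\tilde E(v,U_{-t}\psi)\big)+\la y,U_{-t}\psi-\psi\ra .
\]
Both terms are $O(t)\,\tilde E(\psi)^{1/2}$. Hence $(U_tv-v)/t$ is bounded for $\tilde E$, and its limit $L(X)v$ lies in the domain of $\tilde E$. Taking weight components gives the claim.
\end{proof}

\subsubsection{The cutoff}
If all components of $u\in C^q$ lie in $\cD$ and $\psi\in\cC$, then the series $B(u,\psi)$ converges absolutely. Indeed, the components of the forms $\nabla_k\psi$ belong to a fixed finite set of indices $I$, and $\|(\Gamma_ku)_I\|\le C_I\|u\|$ by \eqref{eq:Gamma}.

\begin{lemma}\label{lem:cutoff}
Suppose that all components of $u\in C^q$ lie in $\cD$, and that $|B(u,\psi)|\le C\|\psi\|_W$ for all $\psi\in\cC$. Then $u\in W$.
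\end{lemma}

\begin{proof}
We may assume $q\ge1$. For a large integer $J$, let $\eta$ be the operator which multiplies level $m$ by $\eta(m)=(1-\log m/\log J)_+$. Then $\eta u\in\cC$. On level $m$, the commutator $S_k=[\nabla_k,\eta]$ equals $(\eta(m)-\eta(m-k))\Gamma_k$, and it vanishes for $k\ge m$. We claim that
\begin{equation}\label{eq:commutator}
\sum_{k\ge1}k^{-3}\|S_k\psi\|^2\le\frac{Cq^2}{\log J}\|\psi\|^2\qquad(\psi\in C^q).
\end{equation}
By \eqref{eq:Gamma}, it suffices to bound $\sum_{k<m}k^{-3}m^2(\eta(m-k)-\eta(m))^2$ uniformly in $m$. The terms with $k\le m/2$ vanish unless $m\le2J$, and each is at most $4/(k\log^2J)$. The terms with $k>m/2$ add up to at most
\[
\frac8{m\log^2J}\sum_{i=1}^m\log^2\frac mi\le\frac{16}{\log^2J}.
\]
This proves \eqref{eq:commutator}. In particular, $\eta$ is bounded on $W$, uniformly in $J$.

Since $\eta(m)\le\eta(m-k)$, we can write $S_k\eta=\eta\tilde S_k$ with $\|\tilde S_ku\|\le\|S_ku\|$. Then
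\[
B(u,\eta^2u)=\sum_{k\ge1}k^{-3}\big\la\nabla_k\eta u-S_ku,\ \nabla_k\eta u+\tilde S_ku\big\ra .
\]
The left side is at most $C\|\eta u\|_W$ in absolute value. By \eqref{eq:commutator}, it follows that $\|\eta u\|_W$ stays bounded as $J\to\infty$. Since $\eta u\to u$ in $C^q$, we get $u\in W$.
\end{proof}

\subsubsection{The Laplacian}
Let $\Delta$ be the self-adjoint operator of the form $B$ on $W$.

\begin{theorem}\label{thm:hodge}
In every degree, $dd^*+d^*d=\Delta+M$ as self-adjoint operators. In particular, $\Dom d\cap\Dom d^*=W$.
\end{theorem}

\begin{proof}
The proof has three steps.

\smallskip
\noindent\textbf{Step 1.} We show that $\cC_2$ is a core for $\Delta$. For $\psi=ve^I\in\cC_2$ we have $\psi\in\Dom\Delta$, with
\[
\Delta\psi=(Nv)e^I+\sum_{k\ge1}k^{-3}\big(L_kv\,\Gamma_{-k}e^I+L_{-k}v\,\Gamma_ke^I+v\,\Gamma_{-k}\Gamma_ke^I\big).
\]
Only finitely many $\Gamma_ke^I$ are nonzero. By \eqref{eq:Gamma}, the sum has norm at most $C_I(E(v)+\|v\|^2)^{1/2}$.

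Let $u$ be orthogonal to $(\Delta+1)\cC_2$. Then $|\la u_I,(N+1)v\ra|\le C(E(v)+\|v\|^2)^{1/2}$ for all $v\in\cD_2$ of weight $h-|I|$, so $u_I\in\cD$. Moreover, $B(u,\psi)=\la u,\Delta\psi\ra=-\la u,\psi\ra$ for $\psi\in\cC_2$. The equality $B(u,\psi)=-\la u,\psi\ra$ extends to $\psi\in\cC$, since $\cD_2$ is a core for $E$. By Lemma \ref{lem:cutoff}, $u\in W$. Hence $\|u\|_W^2=0$.

\smallskip
\noindent\textbf{Step 2.} We show that $d\cC_2\subset W$. We have $d(ve^I)=dv\wedge e^I+v\,de^I$, and exterior multiplication by $e^I$ is bounded for the norms $\|\cdot\|_W$. After replacing $h$ by the weight of $v$, it suffices to treat $u=dv$ with $v\in\cD_2$. Its components $L_kv$ lie in $\cD$ by Lemma \ref{lem:regularity}.

Put $u^J=\sum_{k\le J}(L_kv)e^k\in\cC$, and let $\psi=ye^j\in\cC_2$. Polarizing Proposition \ref{prop:bochner} gives
\begin{equation}\label{eq:polarized}
B(u^J,\psi)+\la Mu^J,\psi\ra=\la du^J,d\psi\ra+\la d^*u^J,d^*\psi\ra .
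\end{equation}
As $J\to\infty$, the left side tends to $B(u,\psi)+\la Mu,\psi\ra$. By Lemma \ref{lem:regularity}, $d^*\psi\in\cD$. So the last term tends to $\la dv,dd^*\psi\ra=\la Nv,d^*\psi\ra$.

The components of $du^J$ of level at most $J$ vanish. The coefficient of $e^ke^j$ in $du^J$ is $(k-j)L_{k+j}v$ for $J-j<k\le J$, and it is $L_kL_jv$ for $k>J$. Hence, for large $J$,
\[
|\la du^J,d\psi\ra|\le J\sum_{J-j<k\le J}\frac{\|L_{k+j}v\|\,\|L_ky\|}{k^3}+\sum_{k>J}\frac{\|L_kL_jv\|\,\|L_ky\|}{k^3}.
\]
The second sum tends to zero. The first sum, without the factor $J$, is a summable sequence in $J$. So the right side tends to zero along a subsequence, and \eqref{eq:polarized} gives
\[
B(u,\psi)=\la Nv,d^*\psi\ra-\la Mu,\psi\ra .
\]
By linearity and density this holds for all $1$-forms $\psi\in\cC$. The right side is bounded by $C\|\psi\|_W$, so $u\in W$ by Lemma \ref{lem:cutoff}.

\smallskip
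\noindent\textbf{Step 3.} By Lemma \ref{lem:regularity}, $d^*\cC_2\subset\cC$. Together with Step 2, this puts $\cC_2$ in the domain of $dd^*+d^*d$. That operator is self-adjoint, because $d$ is closed and densely defined with $d^2=0$. By Proposition \ref{prop:bochner}, it agrees with $\Delta+M$ on $\cC_2$. By Step 1, the two operators are equal.
\end{proof}

\section{Quantization}

In this Section, we prove a spectral gap and then exhibit a form whose energy lies below it. Throughout, $h$ is given by \eqref{eq:parameters}, $n=\lfloor\beta\rfloor$ and $I_0=\{1,\dots,n\}$.

\subsection{The vanishing theorem}
We follow the curvature argument used in finite dimensions by Griffiths and Schmid \cite{GS}. Condition \eqref{eq:regular} says that
\[
\gamma=\tau\min_{k\ge1}\Big|1-\frac{\beta^2}{k^2}\Big|-\frac{13}6(n+1)
\]
is positive. Writing $I\triangle I_0$ for the symmetric difference, put
\[
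\gamma_I=\sum_{k\in I\triangle I_0}\Big(\tau\Big|1-\frac{\beta^2}{k^2}\Big|-\frac{13}6\Big)-\frac{13}6n .
\]

\begin{proposition}\label{prop:gap}
For $u\in\Dom d\cap\Dom d^*$ of degree $q$,
\begin{equation}\label{eq:basic}
\|du\|^2+\|d^*u\|^2\ge\sum_{k=1}^n\frac{\|\nabla_{-k}u\|^2}{k^3}+\sum_{k>n}\frac{\|\nabla_ku\|^2}{k^3}+\sum_I\gamma_I\|u_Ie^I\|^2 .
\end{equation}
If $(c,\beta)$ is regular, the spectrum of $dd^*+d^*d$ lies in $[\gamma,\infty)$ for $q\ne n$, and in $\{0\}\cup[\gamma,\infty)$ for $q=n$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:hodge}, it suffices to prove \eqref{eq:basic} for $u\in\cC$. The commutator $[\nabla_k,\nabla_{-k}]$ multiplies $u_Ie^I$ by $\lambda_k+k^2\sum_{j\in I}r(j/k)$, where
\[
r(x)=\alpha(x)-\alpha((x-1)_+)-2x,\qquad \alpha(x)=\frac{(x+2)^2x^3}{(x+1)^3}.
\]
We have $\alpha(x)=x^2+x-2+\sigma(x+1)$ with $\sigma(y)=2y^{-1}+y^{-2}-y^{-3}$. The function $\sigma$ decreases on $[1,\infty)$, and $\sigma(1)=2$. Hence $r(x)\le x^2-x\le0$ for $x\le1$, and $r(x)=\sigma(x+1)-\sigma(x)\le0$ for $x\ge1$. Using Lemma \ref{lem:weakstrong} to pass from $\cA$ to $\cD$, we get
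\[
\|\nabla_ku\|^2\ge\|\nabla_{-k}u\|^2-\lambda_k\|u\|^2 .
\]
Insert this in Proposition \ref{prop:bochner} for $k\le n$. The coefficient of $\|u_Ie^I\|^2$ becomes
\[
\sum_{k\in I\triangle I_0}\frac{|\lambda_k|}{k^3}-\sum_{k\in I}\frac{\rho_k}{k^3}.
\]
It is at least $\gamma_I$, because $\rho_k\le\frac{13}6k^3$ and $\#I\le n+\#(I\triangle I_0)$.

For a regular pair, $\gamma_I\ge\gamma$ whenever $I\ne I_0$. This gives the claim for $q\neq n$. The nonzero spectrum in degree $n$ is contained in the union of the spectra in degrees $n\pm1$, since $d^*d$ and $dd^*$ have the same nonzero spectrum.
\end{proof}

\subsection{Harmonic forms}
We now construct an almost harmonic form, modelled on the Gaussian peak forms of finite-dimensional complex geometry \cite{demailly,BS}.

\subsubsection{The semiclassical limit}
Let $\EE$ denote expectation for the probability measure proportional to $|R|^\tau\hat\nu$, and put $z_k=\sqrt\tau\,a_k$.

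\begin{lemma}\label{lem:gaussian}
As $c\to\infty$, the following holds.
\begin{enumerate}
\item[(i)] All moments of $\tau\vartheta$ stay bounded.
\item[(ii)] The $z_k$ converge jointly, in law and with all moments, to independent complex Gaussians with densities proportional to $\exp(-k^3|z_k|^2)$.
\item[(iii)] $\sqrt\tau(|a_k|-|b_k|)\to0$ in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
The measure is proportional to $e^{(2-\tau)\vartheta}\nu$. In Theorem \ref{thm:ACSW} we have $\kappa\to0$ and $\tau\kappa/2\to1$. So $x^2\to0$ for $\lambda=2-\tau$, and $x^2\to\frac12$ for $\lambda=2-\tau/2$. Hence $\EE e^{\tau\vartheta/2}$ is bounded, which proves (i). By Lemma \ref{lem:area}, all moments of $z_k$ and of $\sqrt\tau\,b_k$ are bounded too.

For $k\ge1$, equation \eqref{eq:ibp} becomes
\begin{equation}\label{eq:stein}
\EE[\ell_{-k}G]=-\tau\,\EE\big[(s_k+\tfrac12p_k)G\big].
\end{equation}
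Here $s_k+\frac12p_k$ is $k^3a_k$ plus terms of order at least two in the $a_j$. The constant term of the polynomial $\ell_ia_j$ is $\delta_{ij}$, for all $i\in\Z$. For a polynomial $G(z,\bar z)$, division by $\sqrt\tau$ therefore gives
\[
\EE[\partial G/\partial\bar z_k]=k^3\EE[z_kG]+O(\tau^{-1/2}).
\]
In the limit, these relations and their conjugates determine all moments recursively. They are the Gaussian moments, which proves (ii).

For (iii), take $G=b_k\bar R^k$ in \eqref{eq:stein}. By \eqref{eq:variation} and Lemma \ref{lem:area}, $\ell_{-k}G=|R|^{2k}+O(\sqrt\vartheta)$. Hence $\tau k^3\EE[a_kb_k\bar R^k]\to-1$. By (ii) and symmetry, $\tau k^3\EE|a_k|^2$ and $\tau k^3\EE|b_k|^2$ tend to $1$. Thus $\tau\EE|\bar a_k+b_k\bar R^k|^2\to0$, and $|R|\to1$ in probability.
\end{proof}

\subsubsection{A test form}
Fix $\beta\notin\Z$. Let $F$ be a smooth, compactly supported, nonzero function of $|z_1|^2,\dots,|z_J|^2$, and put
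\begin{equation}\label{eq:test}
v_F=F\,R^r\bar R^{r'},\qquad r+r'=\frac\tau2,\qquad r-r'=h-|I_0| .
\end{equation}
Both weights of $v_F$ are equal to $h-|I_0|$, and $r'=\tau\beta^2/4+|I_0|/2$.

\begin{proposition}\label{prop:test}
For every $\epsilon>0$ there is a function $F$ such that, for all large $c$, the form $u=v_Fe^{I_0}$ lies in $\cC$ and satisfies
\[
\|du\|^2+\|d^*u\|^2\le\epsilon\tau\|u\|^2 .
\]
\end{proposition}

\begin{proof}
For $k\ge1$ we have $L_kv_F=\sqrt\tau\,Y_kR^r\bar R^{r'}$, where
\[
Y_k=\sum_{j\le J}\Big(\ell_ka_j\frac{\partial F}{\partial z_j}-\overline{\ell_{-k}a_j}\,\frac{\partial F}{\partial\bar z_j}\Big)-\frac{r'}{\sqrt\tau}\,\bar p_kF .
\]
For $k>J$ the terms $\ell_ka_j$ vanish. By Lemmas \ref{lem:area} and \ref{lem:gaussian}(i), for $K>J$,
\[
\sum_{k\ge K}k^{-3}\EE|Y_k|^2\le C_F\big(K^{-2}+\tau^{-1}\big).
\]
In particular $v_F\in\cD$. The linear part of $p_k$ is $2ka_k$. By Lemma \ref{lem:gaussian}(ii) and this tail bound,
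\begin{equation}\label{eq:limit}
\lim_{c\to\infty}\frac{E(v_F)}{\tau\|v_F\|^2}=\sum_{k\ge1}\frac{\EE_\infty|D_kF|^2}{k^3\,\EE_\infty|F|^2},\qquad
D_k=\frac\partial{\partial z_k}-\frac{k\beta^2}2\bar z_k ,
\end{equation}
where $\EE_\infty$ is the Gaussian expectation.

Put $\omega_k=k(k^2-\beta^2)=\lambda_k/\tau$. For $J>n$, we first evaluate the right side on
\[
F_J=\exp\Big(\frac12\sum_{k\le J}(k^3-|\omega_k|)|z_k|^2\Big).
\]
For $k\le J$ we have $D_kF_J=\frac12(\omega_k-|\omega_k|)\bar z_kF_J$, and weighting by $|F_J|^2$ changes the variance of $z_k$ to $1/|\omega_k|$. So the right side of \eqref{eq:limit} equals
\[
\sum_{k\le n}\frac{|\omega_k|}{k^3}+\sum_{k>J}\frac{\beta^4}{4k^4}.
\]
Take $J$ large, and let $F$ be $F_J$ times a cutoff equal to $1$ on a large ball. Then, for all large $c$,
\[
E(v_F)\le\Big(\sum_{k\le n}\frac{|\lambda_k|}{k^3}+\epsilon\tau\Big)\|v_F\|^2 .
\]

Finally, $\Gamma_ke^{I_0}=0$ for $k\ge1$, since lowering an index of $I_0$ produces a repeated index. By Proposition \ref{prop:bochner},
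\[
\frac{\|du\|^2+\|d^*u\|^2}{\|u\|^2}=\frac{E(v_F)}{\|v_F\|^2}-\sum_{k\le n}\frac{|\lambda_k|+\rho_k}{k^3}\le\epsilon\tau .\qedhere
\]
\end{proof}

\subsubsection{Forms harmonic for both actions}
Let $C^{n,n}$ be the Hilbert space of double forms $\sum u_{I,I'}\,e^I\otimes e^{I'}$, where $\#I=\#I'=n$ and $u_{I,I'}$ has weights $(h-|I|,h-|I'|)$ for $(L_0,L_0')$. Let $P$ and $P'$ be the orthogonal projections onto the forms harmonic for the first and for the second action. They commute, because the matrix entries of $P'$ commute with $U$.

\begin{theorem}\label{thm:nonvanishing}
There is a constant $c_n$ such that $PP'\ne0$ for all regular pairs $(c,\beta)$ with $\lfloor\beta\rfloor=n$ and $c\ge c_n$.
\end{theorem}

\begin{proof}
First let $\beta=n+\frac12$. Then $\gamma/\tau$ has a positive limit as $c\to\infty$. By Propositions \ref{prop:gap} and \ref{prop:test}, we can choose $F$ so that $u=v_Fe^{I_0}\otimes e^{I_0}$ satisfies $\|u-Pu\|\le\frac14\|u\|$ for all large $c$.

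Let $u'$ be obtained by replacing $a_k$ with $b_k$ in \eqref{eq:test}. By symmetry, $\|u'-P'u'\|\le\frac14\|u\|$. By Lemma \ref{lem:gaussian}(iii), $\|u-u'\|=o(1)\|u\|$. Hence $\|u-PP'u\|<\|u\|$ for $c\ge c_n$, and $PP'\neq0$.

Now fix $c\ge c_n$. The regular values of $\beta$ in $(n,n+1)$ form an interval containing $n+\frac12$. We move along it by a bounded twist, as in Gromov's argument for K\"ahler hyperbolic manifolds \cite{gromov}. Consider the function
\[
\Phi=\frac1{2\pi}\int_0^{2\pi}(\chi(x)-x)\,dx
\]
on $\widetilde\Xi$. For either action, the derivative of $\Phi$ along a real field $y(x)\partial_x$ is the average of $y$ against a probability measure on the circle. So $\ell_0\Phi=\ell'_0\Phi=-i$, and $|\ell_k\Phi|,|\ell'_k\Phi|\le1$.

Multiplication by $e^{it\Phi}$ is therefore a unitary map from the forms of weight $h$ to those of weight $h+t$. It preserves the class of weight vectors in $\bigcap_k\Dom L_k$, against which $d$ may be tested. Thus, with equality of domains,
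\[
e^{-it\Phi}\,d\,e^{it\Phi}=d+it\sum_{k\ge1}(\ell_k\Phi)\ve_k .
\]
The last operator has norm at most $|t|(\sum k^{-3})^{1/2}$. The same holds for the second action.

After this identification, the closed operator $d+d^*:C^n\to C^{n+1}\oplus C^{n-1}$ changes by a bounded operator of norm $O(t)$. By the gap in Proposition \ref{prop:gap}, the projection onto its kernel is norm continuous on the interval. So $PP'$ is a norm continuous family of projections. It is nonzero at one point, and hence everywhere.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Proposition \ref{prop:gap} to the second action. It shows that $d$ has closed range in every degree, so the cohomology is the space of harmonic forms. This space is zero for $q\ne n$, and $U$ acts on it unitarily. This proves (i). Part (ii) follows from Theorem \ref{thm:nonvanishing}, since $P'\ne0$.

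Let $n=0$. Then \eqref{eq:regular} gives $h>1$, so $\C[a]R^h\subset\cH$. By \eqref{eq:variation}, this space is annihilated by the $L'_k$ with $k\ge1$. Under the $L_k$ it is the irreducible Verma module of weight $(c,h)$. By Proposition \ref{prop:hw} with the two actions exchanged, it exhausts every weight space of $H^0_{(2)}$.

Let $n\ge1$, and suppose that $L_0$ is bounded below on a nonzero closed invariant subspace of $H^n_{(2)}$. Let $u\ne0$ be a vector of lowest weight $m$ in it. The projection of $C^n$ onto the subspace commutes with the $L_k$ and annihilates the weights below $m$. So $u$ is orthogonal to the range of $L_{-k}$, that is, $L_ku=0$ for $k\ge1$. By \eqref{eq:sl2} with $k=1$, we have $m\ge0$. By Proposition \ref{prop:hw}, the $L_0'$-weight of every nonzero component $u_I$ is at least $m$. But that weight is $h-|I|<0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
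For $n=0$, take the highest weight vector. Let $n\ge1$.

(i) Take $u\ne0$ in the range of $PP'$, and write $u=\sum u_Ie^I$ with $u_I\in H^n_{(2)}(\cO_\beta,c)$. Since $u$ is harmonic for the first action, the right side of \eqref{eq:basic} is at most zero.

If $\#I=n$ and $I\ne I_0$, then $I\triangle I_0$ contains some $j\le n$ and some $k>n$, and
\[
\Big|1-\frac{\beta^2}{j^2}\Big|+\Big|1-\frac{\beta^2}{k^2}\Big|\ge\frac{\beta^2}{n^2}-\frac{\beta^2}{(n+1)^2}\ge\frac1{n+1}.
\]
After enlarging $c_n$, we thus have $\gamma_I\ge\frac{13}6n=-\gamma_{I_0}$. Then \eqref{eq:basic} gives $\|u\|^2\le2\|u_{I_0}e^{I_0}\|^2$ and
\[
\sum_{k=1}^n\frac{\|\nabla_{-k}u\|^2}{k^3}+\sum_{k>n}\frac{\|\nabla_ku\|^2}{k^3}\le\frac{13}6n\,\|u_{I_0}e^{I_0}\|^2 .
\]
By \eqref{eq:Gamma}, the $I_0$-component of $\nabla_{\pm k}u$ differs from $(L_{\pm k}u_{I_0})e^{I_0}$ by a vector of norm at most $2n|I_0|\,\|u\|$. Hence $v=u_{I_0}/\|u_{I_0}\|$ satisfies \eqref{eq:coherent}.

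(ii) Let $G_0\subset\Vir$ be a countable dense subgroup. A maximal abelian subalgebra of the commutant decomposes $H^n_{(2)}$ as a direct integral of irreducible representations $\pi_x$ of $G_0$. For $x$ in a set of positive measure, $v_x\ne0$ and the sum in \eqref{eq:coherent}, formed with the vectors $(L_kv)_x$, is at most $C_n\|v_x\|^2$. By \eqref{eq:sl2}, for almost every $x$,
\[
\sum_{k\in\Z}(1+|k|)^{-6}\|(L_kv)_x\|^2<\infty .
\]

Join $\varphi\in G_0$ to the identity by a straight path $\varphi_t$, with logarithmic derivative $X_t$ (including its central part). Then
\[
U(\varphi)v-v=\int_0^1U(\varphi_t)L(X_t)v\,dt ,
\]
and each $U(\varphi_t)$ is a decomposable unitary operator. Hence, for almost every $x$, the norm $\|\pi_x(\varphi)v_x-v_x\|$ is bounded for all $\varphi\in G_0$ by a constant $C_x$ times a fixed Sobolev norm of $X_t$, integrated over $t$. So $\varphi\mapsto\pi_x(\varphi)v_x$ is continuous.

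When $v_x\neq0$, it is a cyclic vector. Then $\pi_x$ is strongly continuous on $G_0$, and it extends to an irreducible representation of $\Vir$ with central charge $c$. Finally, apply the same integral formula to the one-parameter subgroups of a real Fourier basis, at rational times. It shows that $L_kv_x=(L_kv)_x$ for almost every such $x$. Thus $v_x/\|v_x\|$ satisfies \eqref{eq:coherent} on a set of positive measure.
\end{proof}

\appendix
\section{Estimates for univalent functions}

This appendix proves the two estimates used above. Both are deterministic.

\subsection{Analytic vectors}

\begin{lemma}\label{lem:analytic}
For $F\in\cA$ and $K\ge1$ there is a constant $C$ such that
\[
\|L_{k_1}\cdots L_{k_m}F\|\le C^{m+1}m!\qquad\text{whenever all }|k_i|\le K .
\]
\end{lemma}

\begin{proof}
Put $w_j=\varrho^j/(32j^2)$, with $\varrho$ so large that $|a_j|\le w_j$ on $\Xi$ for all $j$. For a polynomial $P(a,\bar a)$, let $[P]$ be the number obtained by replacing each coefficient with its absolute value, and $a_j$ and $\bar a_j$ with $w_j$. This is a submultiplicative norm which dominates $\sup|P|$.

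Since $\sum_{i=1}^{j-1}w_iw_{j-i}\le\frac12w_j$, the coefficient of $z^j$ in $(\hat f/z-1)^i$ has norm at most $2^{1-i}w_j$. By the binomial series, the coefficient of $z^j$ in any fixed integer power of $\hat f/z$ has norm $O(w_j)$. The formulas \eqref{eq:variation}, with the finite expression for $\ell_{-k}\hat f$, now give $[\ell_ka_j]\le Cjw_j$ for $|k|\le K$.

Give $a_j$ and $\bar a_j$ degree $j$, and let $\deg P\le D$. Then $L_k(PR^r\bar R^{r'})=P_1R^r\bar R^{r'}$, where $\deg P_1\le D+K$ and $[P_1]\le C(D+1)[P]$. Iterating this proves the lemma.
\end{proof}

\subsection{An area estimate}

\begin{lemma}\label{lem:area}
On $\Xi$ we have $|a_j|\le C_j\sqrt\vartheta$, and for all $K\ge1$,
\[
\sum_{k\ge K}\frac{|p_k|^2}{k^3}\le C\Big(\frac\vartheta{K^2}+\vartheta^2\Big),\qquad
\sum_{k\ge1}\frac{|\ell_{-k}a_j|^2}{k^3}\le C_j(\vartheta+\vartheta^2).
\]
\end{lemma}

\begin{proof}
Write $\log(\hat f/z)=\sum y_kz^k$ and $\log(\hat g/z)=\sum y'_kz^k$. We use the classical area argument, in the cylindrical metric on $\C^*$. As $\epsilon\to0$, the image of $\{\epsilon<|z|<1\}$ under $f$ has area $2\pi\log(1/\epsilon)+\pi\sum k|y_k|^2+o(1)$, and similarly for $1/g$. The two images are disjoint, and they lie in an annulus of area $4\pi\log(1/\epsilon)+2\pi\vartheta+o(1)$. Hence
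\[
\sum_kk|y_k|^2+\sum_kk|y'_k|^2\le2\vartheta .
\]
Each $y_k$ is bounded on $\Xi$, and $a_j$ is a polynomial in the $y_k$ without constant term. This gives the first bound.

For holomorphic $\phi=\sum_{k\ge1}\phi_kz^k$, the quantity $\|\phi\|_*^2=\sum k^{-3}|\phi_k|^2$ is comparable to $\int_\DD|\phi|^2(1-|z|^2)^2$. The function $\psi=zf'/f-1=\sum ky_kz^k$ satisfies
\[
\int_\DD|\psi|^2\le2\pi\vartheta,\qquad|\psi(z)|^2\le\frac{2\vartheta}{(1-|z|^2)^2}.
\]
So $\|\psi^2\|_*^2\le C\vartheta^2$. Since $p=1+2\psi+\psi^2$ and $\sum_{k\ge K}k^{-1}|y_k|^2\le2\vartheta/K^2$, the second bound follows.

By the Koebe growth theorem, $|z/\hat f|\le4$. For $i\ge1$ this gives
\[
|p\,(z/\hat f)^i-1|\le C_i\big(|p-1|+|\log(\hat f/z)|\big),
\]
and hence $\|p\,(z/\hat f)^i-1\|_*^2\le C_i(\vartheta+\vartheta^2)$. The coefficient of $z^{k+i}$ in this function is $A_{k,i}$. By \eqref{eq:variation}, $\ell_{-k}a_j$ is a combination of $A_{k,1},\dots,A_{k,j}$ with bounded coefficients independent of $k$. This gives the third bound.
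\end{proof}

\begin{thebibliography}{99}

\bibitem{AiM} H. Airault, P. Malliavin, \emph{Unitarizing probability measures for representations of Virasoro algebra}, J. Math. Pures Appl. 80 (2001), 627--667.

\bibitem{ADS} A. Alekseev, R. Dalipi, S. Shatashvili, \emph{Teichm\"uller spaces with conical singularities and Virasoro coadjoint orbits}, arXiv:2611.32644.

\bibitem{AM} A. Alekseev, E. Meinrenken, \emph{Symplectic geometry of Teichm\"uller spaces for surfaces with ideal boundary}, Comm. Math. Phys. 405 (2024).

\bibitem{AS} A. Alekseev, S. Shatashvili, \emph{Path integral quantization of the coadjoint orbits of the Virasoro group and 2-d gravity}, Nuclear Phys. B 323 (1989), 719--733.

\bibitem{ACSW} M. Ang, G. Cai, X. Sun, B. Wu, \emph{SLE loop measure and Liouville quantum gravity}, arXiv:2409.16547.

\bibitem{baverez} G. Baverez, \emph{Unitarising measures for Kac--Moody algebras}, arXiv:2602.06094.

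\bibitem{BJ} G. Baverez, A. Jego, \emph{Conformal welding and the matter--Liouville--ghost factorisation}, arXiv:2502.17076.

\bibitem{BS} R. Berman, J. Sj\"ostrand, \emph{Asymptotics for Bergman--Hodge kernels for high powers of complex line bundles}, Ann. Fac. Sci. Toulouse Math. 16 (2007), 719--771.

\bibitem{BR} M. Bowick, S. Rajeev, \emph{String theory as the K\"ahler geometry of loop space}, Phys. Rev. Lett. 58 (1987), 535--538.

\bibitem{demailly} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier 35 (1985), 189--229.

\bibitem{EFP} L. Eberhardt, D. Fragoso, H. Posthuma, \emph{CFT characters from localization}, arXiv:2609.05211.

\bibitem{FS} S. Fan, J. Sung, \emph{Quasi-invariance for SLE welding measures}, arXiv:2502.15669.

\bibitem{GS} P. Griffiths, W. Schmid, \emph{Locally homogeneous complex manifolds}, Acta Math. 123 (1969), 253--302.

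\bibitem{gromov} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991), 263--292.

\bibitem{kirillov} A. A. Kirillov, \emph{Geometric approach to discrete series of unirreps for Vir}, J. Math. Pures Appl. 77 (1998), 735--746.

\bibitem{KY} A. A. Kirillov, D. V. Yuriev, \emph{Representations of the Virasoro algebra by the orbit method}, J. Geom. Phys. 5 (1988), 351--363.

\bibitem{NS} K.-H. Neeb, H. Salmasian, \emph{Classification of positive energy representations of the Virasoro group}, arXiv:1402.6572.

\bibitem{nelson} E. Nelson, \emph{Analytic vectors}, Ann. of Math. 70 (1959), 572--615.

\bibitem{neretin} Yu. A. Neretin, \emph{Categories of symmetries and infinite-dimensional groups}, Oxford University Press, 1996.

\bibitem{pickrell} D. Pickrell, \emph{On invariant measures for the group of diffeomorphisms of the circle}, arXiv:funct-an/9612009.

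\bibitem{raeymaekers} J. Raeymaekers, \emph{Quantization of conical spaces in 3D gravity}, arXiv:1412.0278.

\bibitem{schmid} W. Schmid, \emph{$L^2$-cohomology and the discrete series}, Ann. of Math. 103 (1976), 375--394.

\bibitem{shigekawa} I. Shigekawa, \emph{De Rham--Hodge--Kodaira's decomposition on an abstract Wiener space}, J. Math. Kyoto Univ. 26 (1986), 191--202.

\bibitem{witten} E. Witten, \emph{Coadjoint orbits of the Virasoro group}, Comm. Math. Phys. 114 (1988), 1--53.

\bibitem{zhan} D. Zhan, \emph{SLE loop measures}, Probab. Theory Related Fields 179 (2021), 345--406.

\end{thebibliography}

\end{document}
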